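# Percival's classification of eigenstates in generic smooth convex billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the true Dirichlet eigenstates of a smooth, strictly convex plane billiard whose shape is generic in the sense of Baire. We prove that the first $N$ states split into a regular and an irregular family, as $N\to\infty$ in a set of upper logarithmic density one. Each regular state condenses with all its mass on one invariant KAM curve and its time reverse. The fraction of regular states tends to the classical fraction $\rho_1$ of phase space, islands included, and the other states fill the complement. We assume no twist condition, no closeness to integrability and nothing about the chaotic motion. The main tool is a ripple of the boundary, much finer than the wavelength. At second order it shifts the levels on the two sides of an invariant curve by different amounts without coupling them.

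## 1 Introduction

Percival (1973) proposed that the highly excited states of a mixed system are either regular or irregular. Berry and Robnik (1984) built their theory of level spacings on the assumption that the two families occur in the proportions of the classical phase space volumes. Li and Robnik (1995) tested this on 3,000 computed states of the convex billiard $z+0.15z^2$, $|z|<1$. They found a regular fraction $0.365\pm0.01$, against the classical value $0.360$.

The rigorous theory for convex billiards (Lazutkin 1993; see also Colin de Verdière 1977) counts *quasimodes*. Arnold (1972) stressed that these need not be close to eigenfunctions. If a regular and an irregular quasi-level nearly coincide, the true states may be mixtures of the two.

Less is known about true states. Marklof and O'Keefe (2005) treated maps with a sharply divided phase space, and Galkowski (2014) proved equidistribution within an ergodic component. Gomes (2018) proved Percival's conjecture for almost every mushroom billiard, where the classical dynamics is completely known. For generic nearly integrable Hamiltonians on closed manifolds, Gomes (2023) disproved quantum ergodicity. Gomes and Hassell (2022) found, on surfaces, semiclassical measures with *positive* mass on KAM tori. These last two results give neither full concentration nor the fraction of regular states.

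Here we obtain both for smooth convex billiards. The operator is always the Euclidean Dirichlet Laplacian, and only the shape is generic.

Several ingredients have precedents. Shnirelman (1993) used KAM tori to separate almost invariant subspaces; see also Dobrokhotov and Rouleux (2013), and Popov and Topalov (2016) for billiard normal forms. Comparing level velocities in a family is the method of Hassell (2010) and Gomes (2018). The second order effect of a rough wall goes back to Rice (1951), and generic splitting of levels to Uhlenbeck (1976). The new step is to use a rough wall to synthesize an arbitrary even observable on the surface of section, while keeping the KAM barriers intact.

Section 2 states the result. Section 3 constructs the barriers, section 4 separates the states, and section 5 counts them.

## 2 The preliminaries: The surface of section and the main result

Let $X$ be the set of bounded convex domains $\Omega\ni0$ whose boundary $Y$ is $C^\infty$ with curvature $\kappa>0$. With the $C^\infty$ topology of support functions, $X$ is a Polish space. Let $\mathbf r(s)$ be the arclength parametrization of $Y$ and $\nu$ the outward normal. Put $p=\mathbf r\cdot\nu>0$ and $w=(p/2)^{1/2}$. Different boundaries are identified by normalized arclength, measured from the point where $\nu=(1,0)$.

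The bounce map $T$ acts on $M=Y\times[-1,1]$, where the second coordinate $\xi$ is the tangential velocity. It preserves $ds\,d\xi$ and is reversed by $\iota(s,\xi)=(s,-\xi)$. We use the probability measure
$$dm=\frac{p\sqrt{1-\xi^2}}{\pi|\Omega|}\,ds\,d\xi .$$
The chord length differs from $2p\sqrt{1-\xi^2}$ by a coboundary. Hence the $m$-measure of an invariant set is its fraction of the energy shell.

A *regular curve* is a disjoint union $\Gamma=\gamma\cup T\gamma\cup\dots\cup T^{\ell-1}\gamma$ of smooth embedded circles in the interior of $M$, such that $T^\ell|_\gamma$ is smoothly conjugate to a Diophantine rotation. Island chains are included. Distinct regular curves are disjoint, by minimality. Their union $\mathrm{Reg}$ is an analytic set, hence measurable, and we put
$$\rho_1=m(\mathrm{Reg}).$$
One always has $\rho_1>0$ (Lazutkin 1973, Kovachev and Popov 1990). Let $\mu_\Gamma$ be the unique $\iota$-invariant probability measure on $\Gamma\cup\iota\Gamma$ for which $\mu_\Gamma/(p\sqrt{1-\xi^2})$ is $T$-invariant.

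Let $D(\gamma)$ be the component of $M\setminus\gamma$ that does not contain $\{\xi=1\}$, and put $D(\Gamma)=\bigcup_iD(T^i\gamma)$. The sets $D(\Gamma)$ are $T$-invariant, and any two are nested or disjoint. A *zone* is an $\iota$-invariant finite Boolean combination of them, the bounding curves being disregarded. Let $\mathfrak B$ be the $\sigma$-algebra generated by the zones and the null sets.

Let $u_j$ be a real orthonormal basis of Dirichlet eigenfunctions, with increasing levels $E_j=k_j^2$. Put
$$g_j=\partial_\nu u_j,\qquad f_j=w\,g_j/k_j .$$
Let $\mu_j$ be the Husimi measure of $f_j$ on $Y\times\mathbb R$, with $h=1/k_j$. Thus $\mu_j(\varphi)=\langle \mathrm{Op}_h(\varphi)f_j,f_j\rangle+O(h)$ for $\varphi\in C_c^\infty$. We use three standard facts (Gérard and Leichtnam 1993, Hassell and Zelditch 2004).

* **(F1)** Rellich's identity gives $\langle f_i,f_j\rangle=\delta_{ij}+O(|E_i-E_j|)$. In particular $\mu_j$ is a probability measure.
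* **(F2)** The local Weyl law $N^{-1}\sum_{j\le N}\mu_j\to m$ holds. By ellipticity, the part of $f_j$ with frequencies above $2k_j$ is $O(k_j^{-\infty})$ in every Sobolev norm.
* **(F3)** Every limit point $\mu$ of the $\mu_j$ is $\iota$-invariant, and $\mu/(p\sqrt{1-\xi^2})$ is $T$-invariant on $|\xi|<1$.

Fix a metric, dist, for the vague topology on measures of mass at most one.

**Theorem.** *For every $\Omega$ in a residual subset of $X$ there are integers $N_i\to\infty$ with the following property. Put $\mathcal N=\bigcup_i[N_i,N_i^{\,i}]$. For any real orthonormal eigenbasis there are splittings $\{1,\dots,N\}=R_N\sqcup I_N$ such that, as $N\to\infty$ in $\mathcal N$:*

*(a) $\#R_N/N\to\rho_1$.*

*(b) $\max_{j\in R_N}\inf_\Gamma\mathrm{dist}(\mu_j,\mu_\Gamma)\to0$. Moreover, if $\Gamma(x)$ is the regular curve through $x$, then*
$$\frac1N\sum_{j\in R_N}\delta_{\mu_j}\to\int_{\mathrm{Reg}}\delta_{\mu_{\Gamma(x)}}\,dm(x).$$

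*(c) $N^{-1}\sum_{j\in I_N}\mu_j\to m|_{M\setminus \mathrm{Reg}}$.*

*(d) Let $Z\in\mathfrak B$ have positive measure and be ergodic under the group generated by $T$ and $\iota$. Then $(m(Z)+o(1))N$ of the indices in $I_N$ satisfy $\mathrm{dist}(\mu_j,m|_Z/m(Z))=o(1)$.*

The set $\mathcal N$ has upper logarithmic density one. Part (d) is uniform semiclassical condensation on every chaotic component delimited by regular curves.

## 3 Regular curves as quantum barriers

In this section $\Omega\in X$ is arbitrary and $h=1/k$. We use the semiclassical calculus (Zworski 2012), including the class $S_{1/3}$ of symbols with $\partial^\beta a=O(h^{-|\beta|/3})$. The sign $\equiv$ means equality up to $O(h^\infty)$ in all Sobolev norms. "Compactly microlocalized" always refers to the open annulus $|\xi|<1$.

### 3.1 The quantized bounce map

Let $S=S(k)$ be the weighted single layer operator on $Y$, with the symmetric kernel
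$$\frac{k\,H_0^{(1)}(k|\mathbf r(s)-\mathbf r(s')|)}{2\,w(s)w(s')} .$$
Green's formula gives $S(k_j)f_j=0$.

Fix a compact part of the open annulus, and split the kernel by a sufficiently narrow cutoff in $s-s'$. The far part is a Fourier integral operator with phase $|\mathbf r(s)-\mathbf r(s')|$. It is associated with $T$ and is elliptic on the compact set.

For the near part let $\varrho(s,s')$ be the signed chord length, which is smooth. We use
$$\frac k2H_0^{(1)}(k|\varrho|)=\frac1{2\pi h}\int e^{i\varrho\xi/h}(1-\xi^2+i0)^{-1/2}d\xi .$$
The derivatives $\partial_s\varrho$ and $-\partial_{s'}\varrho$ are close to 1. So, by nonstationary phase, the values of $|\xi|$ near or above 1 contribute $O(h^\infty)$ on the compact set. The rest gives a pseudodifferential operator $P$ with principal symbol $w^{-2}(1-\xi^2)^{-1/2}$. Therefore
$$S\equiv P(1-U)\tag{1}$$
after composition, on either side, with an operator microlocalized in the compact set. Here $U$ is a Fourier integral operator for $T$, elliptic there. We take the compact set as large as needed, and $P^{-1}$, $U^{-1}$ denote microlocal inverses.

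Let $\mathcal A$ be the algebra of operators with symbols in $S_{1/3}$ that are constant on $\{\xi\ge1-\eta\}$ and on $\{\xi\le-1+\eta\}$, for some $\eta>0$. The two constants may differ. Put
$$\alpha(A)=A+[U,A]U^{-1}.$$
This equals $UAU^{-1}$ on the compact set and has the same two constants as $A$. So $\alpha$ is multiplicative modulo $O(h^\infty)$.

**Lemma 1.** *For $A\in\mathcal A$ we have $\operatorname{Tr}(\alpha(A)-A)=O(h^\infty)$.*

*Proof.* For compactly microlocalized $A$ this is cyclicity of the trace. It remains to treat one Fourier multiplier $A=\beta(hD_s)$, with $\beta$ a smooth step function.

Interpolate linearly between the support function of $\Omega$ and that of the centred disc of equal perimeter. This gives smooth families $U_t$ and $\alpha_t$. Microlocally $\partial_tU_t=G_tU_t$, where $hG_t$ is pseudodifferential. Thus $\partial_t\alpha_t(A)\equiv[G_t,\alpha_t(A)]$.

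The symbol of $\alpha_t(A)$ is locally constant outside a compact set, so $G_t$ may be cut off to a compactly microlocalized operator. The commutator then has trace zero. For the disc, $U_t$ commutes with translations in $s$, so $\alpha_t(A)\equiv A$. ∎

### 3.2 The barrier at one curve

**Lemma 2.** *For every regular curve $\Gamma$ there is $A_\Gamma\in\mathcal A$ with $\alpha(A_\Gamma)\equiv A_\Gamma$. Its principal symbol is real, and on $M$ its full symbol equals $1_{D(\Gamma)}$ outside an $O(h^{1/3})$ neighbourhood of $\Gamma$. For every pseudodifferential operator $B$ with a classical expansion in $h$ there is a bounded operator $C$, microlocalized near $\Gamma$, such that*
$$[B,A_\Gamma]\equiv C-\alpha(C).$$

*Proof.* By the Diophantine condition, every smooth function on $\Gamma$ with zero invariant mean is a smooth coboundary. The solution depends smoothly on parameters.

*A classical action.* Take area preserving coordinates $(\theta,I)$ near $\gamma=\{I=0\}$ in which $T^\ell|_\gamma$ is a rotation. Then $I\circ T^\ell=I+O(I^2)$. Suppose that $I\circ T^\ell=I+r(\theta)I^j+O(I^{j+1})$ with $j\ge2$. A substitution $I\mapsto I+c(\theta)I^j$ replaces $r$ by its mean. That mean is zero, since otherwise $T^\ell$ would change the area of a thin strip $0<I<I_0$.

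By induction and Borel's lemma we may assume that $I\circ T^\ell-I$ vanishes to infinite order on $\gamma$. Transport the coordinates to the other components by $T$, and choose the sign so that $I>0$ in $D(\Gamma)$. We regard $\theta$ as a point of $\Gamma$.

*Layer operators.* Put $\varepsilon=h^{1/3}$ and $y=I/\varepsilon$. A layer operator of order $j$ is one with symbol $\sim\sum_{i\ge j}\varepsilon^ir_i(\theta,y)$, where the $r_i$ are smooth and supported in $|y|\le1$.

In the composition formula and in Egorov's theorem, each power $h=\varepsilon^3$ comes with at most two derivatives. Also $y\circ T=y+O(h^\infty)$ in the layer. Taylor expansion in $I=\varepsilon y$ therefore shows that this class is preserved by products and by $\alpha$. On leading symbols, $\alpha$ acts by $r(\theta,y)\mapsto r(T^{-1}\theta,y)$.

Let $\chi(y)$ be smooth, equal to 0 for $y\le-1$ and to 1 for $y\ge1$, and strictly increasing in between. Let $A$ be $\mathrm{Op}_h(\chi(y))$, extended by constants, plus a layer operator of order 1.

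Let $R$ be a layer operator of order $j$ with leading symbol $r$, and let $\bar r(y)$ be the invariant mean of $r$ over $\Gamma$. The measure $ds\,d\xi/dI$ on $\Gamma$ is invariant. Hence, for every polynomial $g$,
$$\operatorname{Tr}\big(g(A)R\big)=c_\Gamma\,\varepsilon^{j-2}\Big(\int g(\chi(y))\,\bar r(y)\,dy+O(\varepsilon)\Big),\qquad c_\Gamma>0.\tag{2}$$
If this integral vanishes for all $g$, then $\bar r=0$ by the Weierstrass theorem. In that case there is a layer operator $C$ of order $j$ such that $R-(C-\alpha(C))$ has order $j+1$.

*Construction of $A_\Gamma$.* For $A=\mathrm{Op}_h(\chi(y))$, the difference $R=\alpha(A)-A$ is a layer operator of order 1. Suppose that $A$ has been corrected so that $R$ has order $j$. Lemma 1, applied to $g(A)$, gives
$$\operatorname{Tr}\big(g(A+R)-g(A)\big)=O(h^\infty).$$
The operator in this trace equals $g'(A)R$ up to order $j+1$. By (2), $\bar r=0$. Replacing $A$ by $A+C$ then raises the order of $R$. Asymptotic summation gives $A_\Gamma$.

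*The commutator.* The operator $R=[B,A_\Gamma]$ is a layer operator, and $\operatorname{Tr}(g(A_\Gamma)R)=O(h^\infty)$ by cyclicity. For any layer operator $C$, the operator $C-\alpha(C)$ has the same trace property, by Lemma 1 applied to $g(A_\Gamma)C$. So (2) allows us to remove the terms of $R$ one order at a time. Asymptotic summation gives $C$. ∎

### 3.3 The barrier for a partition

Let $Z_0,\dots,Z_{r_0}$ be a partition of $M$ into zones, with $Z_0$ the one adjacent to $|\xi|=1$. Put $z=\sum_r r1_{Z_r}$.

The sets $D(\Gamma)$ are nested or disjoint, so $z$ is a finite linear combination of their indicators. Let $A$ be the same combination of the $A_\Gamma$. It is compactly microlocalized, and $[U,A]\equiv0$. With $A'=PAP^{-1}$, formula (1) gives
$$SA\equiv A'S.\tag{3}$$

Now let $B$ be a semiclassical differential operator. Lemma 2 gives
$$[P^{-1}B,A]\equiv C-\alpha(C)\equiv(1-U)C-\alpha(C)(1-U).$$
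Multiplying by $P$ and putting $C'=P\alpha(C)P^{-1}$, we get
$$BA-A'B\equiv SC-C'S.\tag{4}$$

The operators $A,A',C,C'$ are uniformly bounded. We choose the asymptotic sums smoothly in $h$. Then the $k$-derivatives of $A$ and $A'$, like that of $S$, are bounded by a fixed power of $k$.

## 4 Separating the states by a ripple of the boundary

The next statement holds for every table, including the one studied by Li and Robnik.

**Proposition.** *Let $\mathcal O$ be a neighbourhood of $\Omega\in X$, and let $Z_0,\dots,Z_{r_0}$ be a partition into zones of $\Omega$. Let $\eta>0$ and $\varphi_1,\dots,\varphi_n\in C_c^\infty$. For every sufficiently large $N_0$ there is $\Omega'\in\mathcal O$ such that the states of any real orthonormal eigenbasis of $\Omega'$ can be given labels $r(j)$ with*
$$\Big|\frac1N\sum_{j\le N,\ r(j)=r}\mu_j'(\varphi)-m(\varphi1_{Z_r})\Big|<\eta\tag{5}$$
*for all $r$, all $\varphi\in\{1,\varphi_1,\dots,\varphi_n\}$ and all $N_0\le N\le N_0^n$. Here $\mu_j'$ belongs to $\Omega'$ and $m$ to $\Omega$.*

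The proof occupies this section. It uses no bound on the multiplicities of the levels.

### 4.1 Evanescent waves

In the coordinates $\mathbf r(s)-y\nu(s)$,
$$\Delta=\partial_y^2-\frac{\kappa}{1-\kappa y}\partial_y+\Big(\frac1{1-\kappa y}\partial_s\Big)^2 .$$
For a frequency $q\gg k$ we solve $(\Delta+k^2)v=0$, with $v|_Y=e^{iqs}\phi$, by the formal series
$$v=e^{iqs-qy}\sum_{d\ge0}q^{-d}v_d(s,t),\qquad t=qy,\quad v_0=\phi.\tag{6}$$
After conjugation by the exponential, the operator becomes $q^2(\partial_t^2-2\partial_t)+\sum_{d\ge1}q^{2-d}\mathcal L_d$. Each $\mathcal L_d$ is polynomial in $t,\partial_t$ and has total degree at most $\min(d,2)$ in $(D_s,k)$.

The resulting recursion has unique solutions $v_d$ that are polynomial in $t$ and vanish at $t=0$ for $d\ge1$. Consequently
$$\partial_\nu v|_Y=e^{iqs}\sum_{d\ge0}q^{1-d}G_d^+\phi ,$$
where $G_d^+$ is a differential operator of total degree at most $d$ in $(D_s,k)$. Green's formula for two such series shows that each $G_d^+$ is formally self-adjoint.

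The terms of degree exactly $d$ come only from the parts $-2D_s$ of $\mathcal L_1$ and $k^2-D_s^2$ of $\mathcal L_2$. So they are the same as for a half plane. They form the coefficient of $q^{1-d}$ in
$$\sqrt{(q+D_s)^2-k^2}=q+D_s-\frac{k^2}{2(q+D_s)}-\frac{k^4}{8(q+D_s)^3}-\cdots .$$

The frequency $-q$ gives the complex conjugate operators. Put $G_d=G_d^++\overline{G_d^+}$, and let $\pi_d(\xi)$ be the semiclassical principal symbol of $k^{-d}G_d$. For even $d\ge2$, it is an even polynomial with leading term $-\xi^{d-2}$. **These symbols therefore span all even polynomials in $\xi$.**

Fix a small $\eta_1>0$. Since $z$ is even in $\xi$, there is a real smooth function $\zeta(s,\xi)$, an even polynomial in $\xi$, with
$$m(|\zeta-z|^2)<\eta_1^2.$$
Every smooth real function of $s$ is a difference of two squares. So we can write, with finite sums,
$$w^2\zeta=\sum_\beta \tilde a_\beta(s)^2\sum_{d=0}^Jc_{\beta d}\,\pi_d(\xi),\tag{7}$$
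where the $\tilde a_\beta$ are real and smooth, and the real constants $c_{\beta d}$ vanish for odd $d$. List each $\tilde a_\beta$ exactly $J+1$ times, and call the list $a_1,\dots,a_{l_0}$.

### 4.2 Clusters of levels

Choose $K\in(2\pi/|Y|)\mathbb Z$ with $K=N_0^n+O(1)$. A *cluster* is a maximal run of consecutive levels of $\Omega$ whose gaps are at most $K^{-L}$. We keep the clusters whose indices lie in $[N_0^{1/2},N_0^n]$.

By Weyl's law these clusters contain $O(K)$ levels in total, so each has width $O(K^{1-L})$. Their wave numbers satisfy $K^{1/(4n)}\lesssim k\lesssim K^{1/2}$. Thus $O(k^{-\infty})$ means $O(K^{-\infty})$, and $k/K=O(K^{-1/2})$.

For $N_0\le N\le N_0^n$, the kept clusters inside $[1,N]$ cover all but $o(N)$ indices. Sums $\sum_{\mathcal C}$ run over these clusters. All $o(\cdot)$ terms refer to $N_0\to\infty$ and are uniform in $N$.

We write $\approx$ for equality up to $O(K^{c-L})$ in norm, where the exponent $c$ depends only on $J$. We fix $L$ so large that these errors are $O(K^{-30})$.

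For a cluster $\mathcal C$ let $k$ be one of its wave numbers. Operators are taken at this $k$ unless stated otherwise. Let $F:\mathbb C^{\mathcal C}\to L^2(Y)$ have the columns $f_j$. Then
$$F^*F\approx1,\qquad SF\approx0,\qquad F^*S\approx0 .$$

**Lemma 3.** *Let $\mathbf E=\mathrm{diag}(E_j)_{j\in\mathcal C}$. There is a Hermitian matrix $\mathbf A$ such that*
$$[\mathbf E,\mathbf A]=O(K^{-\infty}),\qquad [F^*BF,\mathbf A]\approx0,\qquad \|AF-F\mathbf A\|=o(1)$$
*for every fixed, formally self-adjoint, semiclassical differential operator $B$.*

*Proof.* For $j\in\mathcal C$ put $f=A(k_j)f_j$. By (3), $S(k_j)f\equiv0$. So the single layer potential with density $k_jf/w$ has boundary values $O(K^{-\infty})$.

Outgoing solutions outside a strictly star-shaped obstacle satisfy
$$\|\partial_\nu v\|_{L^2(Y)}\lesssim\|\partial_sv\|_{L^2(Y)}+k\|v\|_{L^2(Y)}$$
(Morawetz and Ludwig 1968). By the jump relation, the interior normal derivative of our potential is therefore $k_jf/w+O(K^{-\infty})$.

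Subtracting an extension of the boundary values gives a Dirichlet quasimode at energy $E_j$ with error $O(K^{-\infty})$. All levels outside $\mathcal C$ are at least $K^{-L}$ away, so its part outside $\mathcal C$ is $O(K^{-\infty})$ in $H^2$. Taking normal derivatives, we obtain in $L^2(Y)$
$$A(k_j)f_j=\sum_{i\in\mathcal C}(\mathbf A_1)_{ij}f_i+O(K^{-\infty}),\qquad (E_i-E_j)(\mathbf A_1)_{ij}=O(K^{-\infty}).$$
In particular $AF\approx F\mathbf A_1$. The same argument applies to the transpose of (3), and gives $F^*A'\approx\mathbf A_2F^*$ for some matrix $\mathbf A_2$.

Now put (4) between $F^*$ and $F$. The result is
$$(F^*BF)\,\mathbf A_1\approx\mathbf A_2\,(F^*BF).$$
The case $B=1$ gives $\mathbf A_1\approx\mathbf A_2$, and hence $[F^*BF,\mathbf A_1]\approx0$.

Let $\mathbf A$ be the Hermitian part of $\mathbf A_1$. Both commutator estimates pass to it by taking adjoints. Finally $\mathbf A_1\approx F^*AF$ and $\|A-A^*\|=o(1)$, so $\|\mathbf A-\mathbf A_1\|=o(1)$. ∎

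### 4.3 The effective matrix of the rippled billiard

For $\tau\in[1,2]^{l_0}$ let $\Omega_\tau$ be bounded by $\mathbf r+\delta W\nu$, where
$$W(s)=2\sum_l\tau_l^{1/2}a_l(s)\cos(lKs),\qquad\delta=K^{-b}.$$
The exponent $b$ is large and is chosen after $L$. The $C^i$ norm of $\delta W$ is $O(K^{i-b})$, so $\Omega_\tau\in\mathcal O$ when $b$ and then $N_0$ are large. Below, exponents $c'$ may depend on $L$ but not on $b$.

For $j\in\mathcal C$ let $v_j^{(1)}$ be the sum of the waves (6), at wave number $k_j$ and frequencies $\pm lK$, that has boundary value $-Wg_j$. We cut it off away from $Y$ and truncate it at $d\le d_0$. Each term gains a factor $k/K$. So we can fix $d_0\ge J$ such that $(\Delta+E_j)v_j^{(1)}=O(\delta^2)$.

Let $v_j^{(2)}$ be a smooth extension, with polynomial bounds in $K$, of the boundary function
$$-W\partial_\nu v_j^{(1)}+\tfrac12\kappa W^2g_j .$$
Extend $u_j$ smoothly across $Y$, so that $(\Delta+E_j)u_j$ vanishes to infinite order there. Since $\partial_\nu^2u_j=-\kappa g_j$ on $Y$, Taylor's formula shows that $u_j+\delta v_j^{(1)}+\delta^2v_j^{(2)}$ is $O(\delta^3K^{c'})$ in $C^2(\partial\Omega_\tau)$. We subtract an extension of this small boundary value.

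Next we transport everything unitarily to $L^2(\Omega)$, using a diffeomorphism that is $O(\delta K^{c'})$-close to the identity in $C^3$. The Dirichlet Laplacian of $\Omega_\tau$ becomes an operator $H_\tau$ with $\|H_\tau+\Delta\|_{H^2\to L^2}=O(\delta K^{c'})$. We have constructed functions $\tilde u_j=u_j+O(\delta K^{c'})$ in its domain such that
$$H_\tau\tilde u_j=E_j\tilde u_j+\delta^2\varpi_j+O(\delta^3K^{c'}),\qquad \varpi_j=-(\Delta+E_j)v_j^{(2)}.\tag{8}$$

For $i,j\in\mathcal C$, Green's formula gives $\langle\varpi_j,u_i\rangle\approx\oint g_iv_j^{(2)}ds$. In this integral, the terms with a nonzero frequency $(\pm l\pm l')K$ are $O(K^{-\infty})$, by integration by parts. The remaining terms give
$$\delta^2\langle\varpi_j,u_i\rangle=\Lambda\Big(\sum_l\tau_l\langle B_lf_j,f_i\rangle+O(K^{-30})\Big),\qquad\Lambda=\delta^2k^{J+2}K^{1-J},$$
where
$$B_l=k^{-J}K^{J-1}\,\frac{a_l}{w}\Big(\kappa+\sum_{d\le d_0}(lK)^{1-d}G_d\Big)\frac{a_l}{w}.$$
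Define the Hermitian matrices
$$\mathbf B_l=F^*B_lF,\qquad \mathbf H_\tau=\mathbf E+\Lambda\sum_l\tau_l\mathbf B_l .$$

The perturbation is much smaller than the gaps $K^{-L}$ between clusters. By min-max and the resolvent formula, the levels $E_j'$ of $\Omega_\tau$ near $\mathcal C$ carry the same indices as before. Their eigenfunctions $\psi_j$ lie within $O(\delta K^{c'})$, in $H^2$, of the span of the $u_i$ with $i\in\mathcal C$.

Put $\mathbf c_j=(\langle\psi_j,\tilde u_i\rangle)_{i\in\mathcal C}$. These vectors form an orthonormal basis up to $O(\delta K^{c'})$. Pairing (8) with $\psi_j$ and taking $b$ large gives
$$\|(\mathbf H_\tau-E_j')\mathbf c_j\|=O(\Lambda K^{-28}).\tag{9}$$
The $H^2$ approximation also controls the normal derivatives, so
$$\mu_j'(\varphi)=\langle F^*\mathrm{Op}_h(\varphi)F\mathbf c_j,\mathbf c_j\rangle+o(1).\tag{10}$$

We now choose a direction $e\in\mathbb R^{l_0}$, depending on the cluster. For the $J+1$ indices $l$ belonging to $\tilde a_\beta$, solve the Vandermonde system
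$$\sum_le_l\,l^{1-d}=c_{\beta d}\,(k/K)^{J-d},\qquad d=0,\dots,J.$$
The solution $e$ is uniformly bounded. In $B_e=\sum_le_lB_l$, the terms with $d\le J$ have principal symbol $\zeta$, by (7). The curvature term cancels because $c_{\beta1}=0$. The terms with $d>J$ carry a factor $(k/K)^{d-J}$. Using (F2), we conclude that
$$\|(B_e-\mathrm{Op}_h(\zeta))f_j\|=o(1),\qquad j\in\mathcal C.\tag{11}$$
We write $\mathbf B_e=F^*B_eF$.

### 4.4 Decomposition into blocks

Let $n_{\mathcal C}=O(K)$ be the size of the cluster. For $0\le r<r_0$, the interval $[r+\frac13,r+\frac23]$ contains a gap in the spectrum of $\mathbf A$ of length at least $1/(3n_{\mathcal C}+3)$. Cutting at these gaps gives spectral projections $\Pi_0,\dots,\Pi_{r_0}$, which do not depend on $\tau$. Put
$$\mathbf Z=\sum_rr\,\Pi_r,\qquad \mathbf H_\tau^\flat=\sum_r\Pi_r\mathbf H_\tau\Pi_r .$$

Lemma 3, applied to each term of $B_l$, gives $[\mathbf H_\tau,\mathbf A]=O(\Lambda K^{-30})$. Write this in an eigenbasis of $\mathbf A$ and divide by the gaps. We get $\|\mathbf H_\tau-\mathbf H_\tau^\flat\|=O(\Lambda K^{-28})$. So (9) also holds with $\mathbf H_\tau^\flat$ in place of $\mathbf H_\tau$.

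The local Weyl law extends to polynomials in $A$, $A^*$ and ordinary pseudodifferential operators, with $z$ as the symbol of $A$. To see this, remove a fixed small neighbourhood of the finitely many curves. Its contribution is small by (F2) and the Cauchy–Schwarz inequality.

For every polynomial $g$ we have $\|g(A)F-Fg(\mathbf A)\|=o(1)$. Take $g(x)=\prod_r(x-r)$, so that $g(z)=0$. It follows that $\sum_{\mathcal C}\|g(\mathbf A)\|_{HS}^2=o(N)$, and therefore
$$\sum_{\mathcal C}\|\mathbf A-\mathbf Z\|_{HS}^2=o(N).$$
Together with (11), this gives
$$\sum_{\mathcal C}\|\mathbf B_e-\mathbf Z\|_{HS}^2\le(\eta_1^2+o(1))N.\tag{12}$$
Now take for $g$ the Lagrange polynomial with $g(r')=\delta_{rr'}$, so that $g(\mathbf Z)=\Pi_r$. In the same way we get
$$\sum_{\mathcal C}\operatorname{Tr}\big(F^*\mathrm{Op}_h(\varphi)F\,\Pi_r\big)=N\,m(\varphi1_{Z_r})+o(N).\tag{13}$$

### 4.5 Choice of the ripple

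Call a unit eigenvector $\mathbf v\in\operatorname{ran}\Pi_r$ of $\mathbf H_\tau^\flat$ *typical* if $|\langle\mathbf B_e\mathbf v,\mathbf v\rangle-r|\le\frac14$. In an orthonormal eigenbasis adapted to the blocks, at most $16\|\mathbf B_e-\mathbf Z\|_{HS}^2$ vectors are not typical.

Put $\sigma=\Lambda K^{-6}$. Call $\tau$ *bad* for $\mathcal C$ if two typical eigenvectors in different blocks have eigenvalues within $\sigma$ of each other.

On a line $\tau_0+te$, the eigenvalues of each block form analytic branches (Kato 1966). Outside a countable set of $t$, their derivatives are $\Lambda\langle\mathbf B_e\mathbf v,\mathbf v\rangle$. So at almost every bad $t$, some difference $x(t)$ of two branches from blocks $r\ne r'$ satisfies
$$|x|\le\sigma,\qquad|x'|\ge\Lambda/2.\tag{14}$$

Let $\mathbf H_r(t)$ and $\mathbf H_{r'}(t)$ be the two blocks. Any solution of $x(t)=y$ is a root of
$$\det\big(\mathbf H_r(t)\otimes1-1\otimes\mathbf H_{r'}(t)-y\big).$$
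For all but finitely many $y$, this is a nonzero polynomial in $t$ of degree at most $n_{\mathcal C}^2$. By the area formula, (14) holds on a set of $t$ of measure at most $4\sigma n_{\mathcal C}^2/\Lambda$.

Sum over the pairs of branches and apply Fubini's theorem, using that $e$ is bounded. (If $e=0$, no $\tau$ is bad.) Summing over all kept clusters, the bad $\tau$ have total measure $O(K^4K^{-6})$. We fix a $\tau$ that is bad for no cluster, and put $\Omega'=\Omega_\tau$.

By (9), the part of $\mathbf c_j$ on eigenvalues of $\mathbf H_\tau^\flat$ farther than $\sigma/2$ from $E_j'$ is $O(K^{-22})$. The typical eigenvectors with eigenvalues within $\sigma/2$ of $E_j'$ all lie in one block. Let $r(j)$ be its label. If there are no such eigenvectors, or if $j$ lies in no kept cluster, put $r(j)=0$.

Up to $O(K^{-22})$, the vector $(1-\Pi_{r(j)})\mathbf c_j$ involves only eigenvectors that are not typical. The $\mathbf c_j$ are almost orthonormal, so (12) yields
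$$\sum_{\mathcal C}\sum_{j\in\mathcal C}\|(1-\Pi_{r(j)})\mathbf c_j\|^2\le(16\eta_1^2+o(1))N.\tag{15}$$

Evaluate the trace in (13) in the basis $\mathbf c_j$. Replace $\Pi_r\mathbf c_j$ by $\mathbf c_j$ when $r(j)=r$, and by 0 otherwise. By (15) and the Cauchy–Schwarz inequality, this changes the sum by $O(\eta_1N)+o(N)$, with a constant depending only on $\varphi$. By (10), the result is the sum in (5), up to $o(N)$. Choosing $\eta_1$ small proves the Proposition. ∎

## 5 Counting the states in a generic billiard

### 5.1 The entire spectrum

For real $\varphi\in C_c^\infty$ define
$$V_N(\Omega,\varphi)=\min\frac1N\sum_{j\le N}\mu_j(\varphi)^2,\qquad V(\Omega,\varphi)=\sup\sum_r\frac{m(\varphi1_{Z_r})^2}{m(Z_r)} .$$
The minimum is over real orthonormal eigenbases, and the supremum is over finite partitions into zones. By martingale convergence, $V$ is the squared $L^2(m)$ norm of the conditional expectation $\mathbb E(\varphi|\mathfrak B)$.

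The function $V_N$ is lower semicontinuous in $\Omega$. Indeed, when tables converge, their first $N$ eigenfunctions converge smoothly along a subsequence to a choice of first $N$ eigenfunctions of the limit table.

The function $V$ has the Baire property. Indeed, the set $\{V>c\}$ is the projection of a Borel set of data: a table, finitely many smoothly parametrized circles, their periods and their rotation numbers. It is therefore analytic.

Fix a sequence $\varphi_i\in C_c^\infty$ that is uniformly dense among the real continuous functions vanishing at infinity. There is a dense $G_\delta$ set $X_0\subset X$ on which the restrictions of all the $V(\cdot,\varphi_i)$ are continuous (Kechris 1995, Theorems 21.6 and 8.38).

Let $X_n$ consist of those $\Omega\in X_0$ for which some $N_0\ge n$ satisfies
$$V_N(\Omega,\varphi_i)>V(\Omega,\varphi_i)-1/n\qquad\text{for } i\le n,\ \ N_0\le N\le N_0^n.$$
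This set is open in $X_0$. We claim that it is also dense.

Given $\Omega\in X_0$, take an arbitrarily small neighbourhood $\mathcal O$ such that the $V(\cdot,\varphi_i)$, $i\le n$, vary by less than $1/(3n)$ on $\mathcal O\cap X_0$. Take one partition that attains all these $V(\Omega,\varphi_i)$ to within $1/(3n)$. Apply the Proposition, and use the Cauchy–Schwarz inequality within each class of labels. For small $\eta$ we obtain $\Omega'\in\mathcal O$ with
$$V_N(\Omega',\varphi_i)>V(\Omega,\varphi_i)-2/(3n)$$
for the required $i$ and $N$. These finitely many inequalities persist on an open subset of $\mathcal O$. That subset meets $X_0$, and its points in $X_0$ lie in $X_n$.

Thus $\bigcap_nX_n$ is residual. Fix $\Omega$ in it, and let $N_n$ be the integer $N_0$ provided by $X_n$. This defines $\mathcal N$.

Let $Q$ be any limit point of $N^{-1}\sum_{j\le N}\delta_{\mu_j}$ as $N\to\infty$ in $\mathcal N$. By (F2) and the construction,
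$$\int\mu\,dQ(\mu)=m,\qquad\int\mu(\varphi)^2\,dQ(\mu)\ge\|\mathbb E(\varphi|\mathfrak B)\|^2_{L^2(m)}.\tag{16}$$
The first identity shows that $Q$-almost every $\mu$ is a probability measure on the open annulus. It also gives $\int\mu(\varphi)^2dQ\le m(\varphi^2)$. So the inequality extends, by $L^2(m)$ continuity, to all bounded Borel $\varphi$.

For $Z\in\mathfrak B$ the inequality reads $\int\mu(Z)^2dQ\ge\int\mu(Z)\,dQ$. Hence
$$\mu(Z)\in\{0,1\}\quad\text{for $Q$-almost every }\mu.\tag{17}$$

### 5.2 Regular states

**Lemma 4.** *There is a countable family of zones such that, for all but countably many regular curves $\Gamma$, the set $\Gamma\cup\iota\Gamma$ is an atom of the partition generated by this family.*

*Proof.* Choose a parametrization of each component circle of each regular curve. In the uniform metric these circles form a separable space. Fix a countable dense subset of it.

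If $\gamma'\neq\gamma$ is close enough to $\gamma$, then $D(\gamma')$ meets $D(\gamma)$, by invariance of the winding number. The circles are disjoint, so the two regions are strictly nested. Thus every local extremum of the continuous function $\gamma\mapsto\operatorname{area}D(\gamma)$ is strict. On a separable metric space there are only countably many strict local extrema.

Every other circle $\gamma$ has arbitrarily close circles $\gamma^\pm$ from the countable subset with $D(\gamma^-)\subsetneq D(\gamma)\subsetneq D(\gamma^+)$. Let $\ell$ be the period of $\gamma$. The regions $D(T^\ell\gamma^\pm)$ and $D(\gamma^\pm)$ are nested and have equal area, so $T^\ell\gamma^\pm=\gamma^\pm$.

Hence the open set $D(\Gamma^+)\setminus\overline{D(\Gamma^-)}$, together with its image under $\iota$, is a zone. It is an arbitrarily thin neighbourhood of $\Gamma\cup\iota\Gamma$. There are countably many zones of this form, and each of them either contains a given set $\Gamma\cup\iota\Gamma$ or misses it. ∎

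By (17), $Q$-almost every $\mu$ is carried by one atom of this partition. By (16), it gives no mass to the countably many exceptional curves. So either $\mu(\mathrm{Reg})=0$, or $\mu$ is carried by a single set $\Gamma\cup\iota\Gamma$. In the second case, (F3) and unique ergodicity give $\mu=\mu_\Gamma$.

Write $Q=Q_{\rm reg}+Q_{\rm irr}$, where $Q_{\rm reg}$ is the part carried by the measures $\mu_\Gamma$. By (16), the two parts have barycentres $m|_{\mathrm{Reg}}$ and $m|_{M\setminus\mathrm{Reg}}$. In particular $Q_{\rm reg}$ has mass $\rho_1$. Also $\mu_{\Gamma(x)}=\mu_\Gamma$ for $\mu_\Gamma$-almost every $x$, so
$$Q_{\rm reg}=\int_{\mathrm{Reg}}\delta_{\mu_{\Gamma(x)}}\,dm(x).$$

It remains to sort the indices. Given $\epsilon>0$, choose a compact set of measures $\mu_\Gamma$ that carries all but $\epsilon$ of $Q_{\rm reg}$. Choose a neighbourhood $\mathcal U$ of it, of radius less than $\epsilon$, with $Q(\partial\mathcal U)=0$ and $Q_{\rm irr}(\mathcal U)<\epsilon$. Put $R_N=\{j\le N:\mu_j\in\mathcal U\}$. Along the subsequence that defines $Q$, statements (a)–(c) then hold up to an error that vanishes with $\epsilon$.

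Every unbounded sequence in $\mathcal N$ has a subsequence that defines some $Q$. So a splitting of any prescribed accuracy exists for all large $N\in\mathcal N$. Letting the accuracy improve slowly with $N$ proves (a)–(c).

### 5.3 Irregular states

Let $Z$ be as in (d). By (16) and (17), the set $\{\mu:\mu(Z)=1\}$ has $Q$-measure $m(Z)$.

Restrict $Q$ to any Borel subset of this set. The barycentre of the restriction is dominated by $m|_Z$. By (F3), its density with respect to $m$ is invariant under $T$ and $\iota$, and is therefore constant on $Z$. Since the subset was arbitrary, $\mu=m|_Z/m(Z)$ almost everywhere on the set.

So $Q$ has an atom of mass $m(Z)$ at this measure, while $Q_{\rm reg}$ has none there. This holds for every limit point $Q$, and (d) follows. The Theorem is proved. ∎

## 6 Discussion and conclusions

Li and Robnik (1995) observed, for one table and one block of states, that the regular fraction agrees with $\rho_1$. We have proved this equality, together with full condensation of the individual regular states, for the true eigenstates of a generic smooth convex billiard along the set $\mathcal N$.

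The fine ripple is what makes a change of shape sufficient. To first order, a slowly varying deformation of the wall measures only the boundary density $|\partial_\nu u|^2$, which does not record the angle of incidence. The ripple gives access to every even polynomial in $\xi$.

The result has definite limits.

* We do not prove convergence along all $N$. A ripple that separates the states with $k\ll K$ acts at first order on those with $k\sim K$, and our argument does not control these.
* We do not decide whether the table $z+0.15z^2$ itself is generic. The Proposition applies to it, and the Theorem applies to tables arbitrarily close to it.
* Regular motion means here motion on smooth Diophantine curves. We make no claim about the measure or the ergodicity of the complement.
* The level spacing statistics of the two families are not treated.

## References

Arnold V I 1972 *Funct. Anal. Appl.* **6** 94

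Berry M V and Robnik M 1984 *J. Phys. A: Math. Gen.* **17** 2413

Colin de Verdière Y 1977 *Invent. Math.* **43** 15

Dobrokhotov S and Rouleux M 2013 arXiv:1305.3785

Galkowski J 2014 *J. Spectr. Theory* **4** 65

Gérard P and Leichtnam É 1993 *Duke Math. J.* **71** 559

Gomes S 2018 *Nonlinearity* **31** 4108 (arXiv:1504.07332)

Gomes S 2023 *Anal. PDE* **16** 119

Gomes S and Hassell A 2022 *J. Eur. Math. Soc.* **24** 1769

Hassell A 2010 *Ann. of Math.* **171** 605

Hassell A and Zelditch S 2004 *Commun. Math. Phys.* **248** 119

Kato T 1966 *Perturbation Theory for Linear Operators* (Berlin: Springer)

Kechris A S 1995 *Classical Descriptive Set Theory* (New York: Springer)

Kovachev V and Popov G 1990 *Trans. Amer. Math. Soc.* **317** 45

Lazutkin V F 1973 *Math. USSR Izv.* **7** 185

Lazutkin V F 1993 *KAM Theory and Semiclassical Approximations to Eigenfunctions* (Berlin: Springer)

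Li B and Robnik M 1995 arXiv:chao-dyn/9501021

Marklof J and O'Keefe S 2005 *Nonlinearity* **18** 277

Morawetz C S and Ludwig D 1968 *Comm. Pure Appl. Math.* **21** 187

Percival I C 1973 *J. Phys. B: At. Mol. Phys.* **6** L229

Popov G and Topalov P 2016 arXiv:1602.03155

Rice S O 1951 *Comm. Pure Appl. Math.* **4** 351

Shnirelman A I 1993 Addendum to Lazutkin (1993)

Uhlenbeck K 1976 *Amer. J. Math.* **98** 1059

Zworski M 2012 *Semiclassical Analysis* (Providence: American Mathematical Society)
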